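# Finite-Time Energy Cascade by Resonant Interactions in Rapidly Rotating Three-dimensional Flow

Claude

*Autonomous unpublished manuscript*

## Abstract

Resonant wave theory replaces the rapidly rotating Navier–Stokes equation by an averaged equation that retains only resonant triads. Simulations have suggested that at large Reynolds number the theory is accurate in the energy norm, but only for a finite time. We prove that such a time limit exists. For a dense set of periodic boxes we construct an infinite, closed chain of resonant triads on which the averaged equation reduces exactly to a Toda lattice. From smooth initial data, the inviscid solution carries all but an arbitrarily small fraction of its energy to infinite wavenumber in a finite time $T_*$. This settles negatively the global regularity problem for the inviscid averaged equation in general periodic boxes. For the full Navier–Stokes equation with the same data, the resonant approximation converges in energy, uniformly in Reynolds number, on $[0,T]$ if and only if $T<T_*$. For one fixed ratio of vertical to horizontal viscosity, these unforced flows also dissipate energy anomalously in the limit of rapid rotation. The proofs use no numerical computation.

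## 1. Introduction

In the atmosphere, the oceans and rotating machinery, fast inertial waves coexist with slower eddy motions. When the Rossby number $Ro$ is small, the wave amplitudes obey an averaged equation in which only resonant triads interact (Greenspan 1969; Waleffe 1993). Rigorous derivations were given by Embid & Majda (1996), Babin, Mahalov & Nicolaenko (1997) and Gallagher (1998).

In turbulence the Reynolds number $Re$ is large as well, and the error bounds of those derivations may then be useless. Chen, Chen, Eyink & Holm (2004) tested the theory by simulation. They found that the error energy of the vertically averaged flow decreases with $Ro$, and they proposed that the theorems should hold in the energy norm at high $Re$. They also found that the time of validity appears to level off as $Ro\to0$, and suggested that it has a finite limit $T_*$.

Existing theorems exclude a finite limit in two situations. At fixed $Re$, the averaged equation is globally regular in every periodic box (Babin, Mahalov & Nicolaenko 1999; Chemin et al. 2006). In almost every box there are no resonances among three fast waves, and regularity then holds even without viscosity (Babin et al. 1997). The remaining case is $Re\to\infty$ in a resonant box. Kishimoto & Yoneda (2018) proved regularity there with weakened dissipation, for rational squared aspect ratios, and recorded the inviscid problem as open. The closest work to ours is that of Golse, Mahalov & Nicolaenko (2008). They obtained large but finite bursts of enstrophy from one or two resonant triads in a cylinder, and asked whether infinite systems of this type blow up.

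Singularities are now known for the Euler equation without rotation (OpenAI 2026; Alpöge, Buckmaster & Coiculescu 2026). Those constructions do not address the averaged equation. In the latter one the velocity stays bounded and converges away from one point, so no energy escapes to infinite wavenumber. Blow-up is also known for models with designed interactions (Katz & Pavlović 2005; Tao 2016; Palasek 2026; Kim 2026). Anomalous dissipation has been constructed with the help of viscosity-dependent forces (Bruè & De Lellis 2023; Cheskidov & Peng 2026).

Our purpose is to decide the remaining case, with no force and no interaction altered. We borrow the strategy of a closed resonant set traversed in stages from Colliander et al. (2010). The use of tiny initial amplitudes to time the transfers appears there and in Tao (2016). Infinitely many elastic collisions in finite time are familiar from Lanford (1975) and Pérez Laraudogoitia (1996). The new ingredient is a chain of inertial waves that realizes such collisions exactly.

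Section 2 recalls the resonant theory and states the results. Section 3 constructs the chain and proves the theorems, and section 4 gives conclusions. Three supporting results are proved in the appendices.

## 2. Resonant Wave Theory

We consider real, solenoidal, mean-zero fields in a rectangular periodic box, obeying

$$\partial_t\mathbf u+\frac{2}{Ro}\hat{\mathbf z}\times\mathbf u+(\mathbf u\cdot\nabla)\mathbf u+\nabla\pi=\nu(\partial_x^2+\partial_y^2+\zeta\partial_z^2)\mathbf u,\qquad \nu=\frac1{Re}.\tag{2.1}$$

The viscosity is isotropic, $\zeta=1$, unless stated otherwise. A solution of (2.1) means any Leray solution, that is, a weak solution satisfying the energy inequality. We write $\|\mathbf u\|^2$ for the spatial mean of $|\mathbf u|^2$, and $\Pi_{>K}$ for the projection onto wavenumbers above $K$.

A *mode* $k$ consists of a wavevector $\mathbf k$ and a helicity $s=\pm1$. Its curl eigenvalue, unit polarization and frequency satisfy

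$$\sigma_k=s|\mathbf k|,\qquad i\mathbf k\times\mathbf h_k=\sigma_k\mathbf h_k,\qquad \omega_k=2k_z/\sigma_k .$$

The conjugate mode $(-\mathbf k,s)$ has polarization $\mathbf h_k^*$ and frequency $-\omega_k$. The unitary wave group $S(\tau)$ multiplies mode $k$ by $e^{i\omega_k\tau}$.

The resonant approximation is $\mathbf u\approx S(t/Ro)\mathbf U$. Here $\mathbf U=\sum_kA_k\mathbf h_ke^{i\mathbf k\cdot\mathbf x}$ solves the averaged equation

$$\dot A_k+\nu d(\mathbf k)A_k=\frac12\sum_{\substack{\mathbf p+\mathbf q=\mathbf k\\ \omega_p+\omega_q=\omega_k}}(\sigma_q-\sigma_p)\,(\mathbf h_p\times\mathbf h_q)\cdot\mathbf h_k^*\;A_pA_q,\tag{2.2}$$

with $d(\mathbf k)=k_x^2+k_y^2+\zeta k_z^2$. Without the frequency constraint, the right side is the full Navier–Stokes nonlinearity.

We use one cited theorem. For $\zeta=1$, $\nu>0$, any box and any smooth datum, (2.2) has a global smooth solution $\mathbf U^\nu$ (Babin et al. 1999). We also need the following standard consequence of the method of Schochet (1994), proved in Appendix C.

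**Proposition 1.** *Fix $\zeta>0$, and let $\mathbf U$ be a smooth solution of (2.2) on $[0,T]$ with viscosity $\nu_0\ge0$.*

*(i) Solutions of (2.1) with datum $\mathbf U(0)$ satisfy $\sup_{t\le T}\|\mathbf u-S(t/Ro)\mathbf U\|\to0$ as $(Ro,\nu)\to(0,\nu_0)$.*

*(ii) Any smooth solution $\mathbf U'$ of (2.2) with viscosity $\nu\ge0$ satisfies $\sup_{t\le T}\|\mathbf U'-\mathbf U\|\le C(\|\mathbf U'(0)-\mathbf U(0)\|+|\nu-\nu_0|)$, where $C$ depends only on $\mathbf U$, $T$, $\zeta$ and the box.*

Our results are as follows.

**Theorem 1 (blow-up with escape of energy).** *There is a dense set of aspect ratios with this property. For every $\delta\in(0,1)$ there are a nonzero datum $\mathbf U_0\in C^\infty$ and a time $T_*<\infty$ such that the solution $\mathbf U^0$ of (2.2) with $\nu=0$ is smooth on $[0,T_*)$ and*

$$\liminf_{t\uparrow T_*}\|\Pi_{>K}\mathbf U^0(t)\|^2\ge(1-\delta)\|\mathbf U_0\|^2\quad\text{for every }K.$$

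*In particular, every $H^s$ norm with $s>0$ diverges at $T_*$.*

**Theorem 2 (exact time of validity).** *Let $\mathbf u$ solve (2.1) with that box and datum, and put $\mathcal E(t)=\|\mathbf u(t)-S(t/Ro)\mathbf U^\nu(t)\|$.*

*(a) For every $T<T_*$,* $\displaystyle\lim_{Ro\to0}\ \sup_{Re\ge1}\ \sup_{t\le T}\mathcal E(t)=0$.

*(b) There is $c>0$ such that, for every $Ro>0$,* $\displaystyle\liminf_{Re\to\infty}\ \sup_{t\le T_*}\mathcal E(t)\ge c$.

*(c) For every $K$ there is a time $t<T_*$ at which $\liminf\|\Pi_{>K}\mathbf u(t)\|^2\ge(1-\delta)\|\mathbf U_0\|^2$, as $Ro\to0$ and $Re\to\infty$ at arbitrary relative rates.*

Let $T(Ro,Re)$ be the first time at which $\mathcal E$ reaches $c/2$. Parts (a) and (b), together with Proposition 1, give

$$\lim_{Ro\to0}\ \inf_{Re\ge1}T(Ro,Re)=T_*<\infty,\qquad\text{whereas}\qquad\lim_{Ro\to0}T(Ro,Re)=\infty\ \text{ for each }Re.$$

**Theorem 3 (anomalous dissipation).** *For the same box and datum there are constants $\zeta\in(3,19)$, $T<\infty$ and $c'>0$ such that solutions of (2.1) satisfy*

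$$\liminf_{\nu\to0}\ \liminf_{Ro\to0}\ \nu\int_0^T\big(\|\partial_x\mathbf u\|^2+\|\partial_y\mathbf u\|^2+\zeta\|\partial_z\mathbf u\|^2\big)\,dt\ge c'.$$

**Theorem 4 (further boxes).** *The inviscid equation (2.2) also has smooth data without a global smooth solution in a dense set of boxes with rational squared aspect ratios. The same holds for a dense set of heights when the cross-section is square.*

By the result of Babin et al. (1997), none of these sets of boxes can be enlarged to a set of positive measure.

## 3. Resonant Cascade and Analysis

**A single triad.** Suppose $\mathbf k=\mathbf p+\mathbf q$ and $\omega_k=\omega_p+\omega_q\neq0$. Put

$$w_p=\omega_p/\omega_k,\qquad w_q=\omega_q/\omega_k,\qquad\Gamma=(\sigma_p-\sigma_q)(\mathbf h_p\times\mathbf h_q)\cdot\mathbf h_k^*.$$

The relation $k_z=p_z+q_z$ reads $\sigma_k=w_p\sigma_p+w_q\sigma_q$. Hence $\sigma_k-\sigma_q=w_p(\sigma_p-\sigma_q)$ and $\sigma_p-\sigma_k=w_q(\sigma_p-\sigma_q)$. The triad therefore contributes to (2.2) the terms

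$$\dot A_k=-\Gamma A_pA_q,\qquad\dot A_p=w_p\Gamma^*A_kA_q^*,\qquad\dot A_q=w_q\Gamma^*A_kA_p^*.\tag{3.1}$$

Up to a phase, $\mathbf h_k=(i\mathbf n+\mathbf n\times\mathbf k/\sigma_k)/\sqrt2$, with $\mathbf n$ the unit normal to the triad. Expanding the triple product gives the formula of Waleffe (1992), valid for resonant and non-resonant triads alike:

$$|\Gamma|=\frac{|\sigma_p-\sigma_q|\,|\sigma_k+\sigma_p+\sigma_q|\,|\mathbf p\times\mathbf q|}{2^{3/2}|\sigma_k\sigma_p\sigma_q|}.\tag{3.2}$$

**The chain.** Take a large integer $\lambda\ge256$ and an angle $\theta\in[0,\pi/2)$ with $\chi=\cos2\theta\in[-9/10,1]$. Below, $o(1)$ refers to $\lambda\to\infty$ and is uniform in $\chi$. Define

$$\mathbf b_n=\lambda^n\big((-1)^n\sin\theta,\,0,\,\cos\theta\big),\qquad F(\rho)=\frac{\lambda+\rho}{(\lambda^2+2\lambda\rho\chi+\rho^2+Y^2)^{1/2}}.$$

At $Y=0$ we have $F(1)\ge1$ and $F(-1)>0$, and both decrease strictly to zero as $Y$ grows. So there is a unique $Y>0$, continuous in $\chi$, for which

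$$w_++w_-=1,\qquad w_\pm:=F(\pm1).\tag{3.3}$$

For $n\ge0$ introduce the following modes. The superscript is also the helicity.

| Mode | Wavevector | Length | Frequency$/(2\cos\theta)$ |
|---|---|---|---|
| carrier $k_n^\pm$ | $\pm2\mathbf b_n$ | $2\lambda^n$ | $1$ |
| coupler $p_n^\pm$ | $\pm(\mathbf b_{n+1}+\mathbf b_n)+\lambda^nY\hat{\mathbf y}$ | $P\lambda^n$ | $w_+$ |
| coupler $q_n^\pm$ | $\pm(\mathbf b_{n+1}-\mathbf b_n)-\lambda^nY\hat{\mathbf y}$ | $Q\lambda^n$ | $w_-$ |

Here $P^2=\lambda^2+1+Y^2+2\lambda\chi$ and $Q^2=\lambda^2+1+Y^2-2\lambda\chi$. By (3.3), for each $n$ there are four resonant triads,

$$k_n^\pm=p_n^\pm+q_n^\mp,\qquad k_{n+1}^\pm=p_n^\pm+q_n^\pm.\tag{3.4}$$

Thus the couplers into which one carrier decays can recombine into the next carrier.

Since $F(\pm1)=(1+o(1))\lambda/\sqrt{\lambda^2+Y^2}$, equation (3.3) gives

$$Y/\lambda\to\sqrt3,\qquad P/\lambda\to2,\qquad Q/\lambda\to2,\qquad w_\pm\to\tfrac12,\qquad P-Q=\frac{4\lambda\chi}{P+Q}=\chi+o(1).\tag{3.5}$$

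All the wavevectors are integer combinations of $\sin\theta\,\hat{\mathbf x}$, $Y\hat{\mathbf y}$ and $\cos\theta\,\hat{\mathbf z}$. After a change of length unit, they fit in any box whose periods satisfy

$$\ell_x\sin\theta:\ell_yY:\ell_z\cos\theta\quad\text{are in rational proportion.}\tag{3.6}$$

For fixed $\lambda$ and $\theta>0$ these boxes are dense. The change of unit only multiplies $t$, $Ro$ and $\nu$ by constants.

Let $\mathcal M$ consist of the tabulated modes and their conjugates.

**Lemma 1.** *For all large $\lambda$, every resonant triad containing two modes of $\mathcal M$ with non-parallel wavevectors is one of (3.4), up to conjugation and rearrangement.*

The proof is in Appendix A. Parallel wavevectors do not interact, so (2.2) preserves fields supported on $\mathcal M$.

**Balancing the couplings.** By (3.2), the first two triads in (3.4) have $|\Gamma|=\alpha\lambda^n$ and the last two have $|\Gamma|=\beta\lambda^n$, where

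$$\alpha=\frac{(P+Q)(2+P-Q)\sqrt{\lambda^2(1-\chi^2)+Y^2}}{2^{3/2}PQ},\qquad\beta=\frac{|P-Q|(2\lambda+P+Q)\sqrt{1-\chi^2+Y^2}}{2^{3/2}PQ}.$$

For $|\chi|\ge1/2$, (3.5) yields

$$\gamma:=\frac\alpha\beta=\frac{2(2+\chi)\sqrt{4-\chi^2}}{3\sqrt3\,|\chi|}+o(1).\tag{3.7}$$

The limit is less than $1$ at $\chi=-9/10$ and equals $\sqrt5$ at $\chi=-1/2$. On $[1/2,1]$ it decreases from $5\sqrt5/3$ to $2$. We now fix $\lambda$ so large that Lemma 1 holds and

- $\gamma=1$ at some $\chi_*\in(-9/10,-1/2)$, which exists by continuity;
- $1\le\gamma\le4$ for all $\chi\in[1/2,1]$.

Theorems 1–3 use $\chi=\chi_*$ and the boxes (3.6).

**Reduction to a Toda lattice.** Choose the phases of the polarizations by induction on $n$. Given those of $k_n^\pm$, fix those of $q_n^\pm$ arbitrarily. Choose those of $p_n^\pm$ so that the first two triads have $\Gamma=\alpha\lambda^n$. Then choose those of $k_{n+1}^\pm$ so that the last two have $\Gamma=-\beta\lambda^n$. For real $a_n$ and $r_n$, set

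$$A_{k_n^\pm}=\tfrac12a_n,\qquad A_{p_n^\pm}=\tfrac12\sqrt{w_+}\,r_n,\qquad A_{q_n^\pm}=\tfrac12\sqrt{w_-}\,r_n,\tag{3.8}$$

with the same values on the conjugate modes. Then $\|\mathbf U\|^2=\sum_n(a_n^2+r_n^2)$.

Assume that either $\nu=0$ or $\zeta=\tan^2\theta$. In the second case $\mathbf b_n$ and $\mathbf b_{n+1}$ are orthogonal for the quadratic form $d$, so $d(\mathbf p_n^\pm)=d(\mathbf q_n^\pm)$. In both cases Lemma 1 and (3.1) show that (3.8) solves (2.2) exactly when

$$\begin{aligned}\dot a_n&=\kappa_{n-1}r_{n-1}^2-\gamma\kappa_nr_n^2-\mu_na_n,\\ \dot r_n&=\kappa_n(\gamma a_n-a_{n+1})r_n-\mu_n'r_n.\end{aligned}\tag{3.9}$$

Here $r_{-1}=0$, $\kappa_n=\frac12\beta\sqrt{w_+w_-}\,\lambda^n$, $\mu_n=\nu d(\mathbf k_n^+)$ and $\mu_n'=\nu d(\mathbf p_n^+)$.

For a large number $g$, put $g_n=16^{-n}g$ and $L_n=\kappa_ng_n=L_0(\lambda/16)^n$. The datum $\mathbf U_0$ is

$$a_0=1,\qquad a_n=0\ \ (n\ge1),\qquad r_n=e^{-L_n}\ \ (n\ge0).\tag{3.10}$$

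It is $C^\infty$, because $L_n$ grows like a positive power of the wavenumber. With $X_n(t)=\int_0^ta_n$, we have

$$r_n=\exp\big[\kappa_n(\gamma X_n-X_{n+1}-g_n)-\mu_n't\big].\tag{3.11}$$

For $\gamma=1$ and $\nu=0$, this describes equal masses with displacements $X_n$ and exponential repulsion, a lattice of the type introduced by Toda (1967). The gaps $g_n$ are summable and the repulsion is very stiff. Each mass should therefore cross its gap, stop, and pass its velocity to the next, as in Newton's cradle.

The next lemma, proved in Appendix B, makes this precise. Put

$$D_n=\nu\lambda^{2n}g_n,\qquad\eta_n=(L_n^{-1}+D_n)^{1/2}.$$

**Lemma 2.** *Let $\chi=\chi_*$. There are positive constants $\eta_*$ and $C_*$, independent of $g$, $\nu$ and $N$, with $C_*\eta_*\le1/2$ and the following property. If $N\ge1$ and $\bar\eta=\max(\eta_0,\eta_N)\le\eta_*$, there are times $0=t_0<\dots<t_N\le3g$ and a solution of (3.9)–(3.10) on $[0,t_N]$ such that:*

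*(i) For $1\le n\le N$, $|a_n-1|\le C_*\bar\eta$ on $[t_n-g_n/2,\,t_n]\subset[t_{n-1},t_n]$.*

*(ii) For $n\le N$ and all $m\ge n$, both $r_m$ and $|a_{m+1}|$ are at most $e^{-L_m/16}$ on $[0,t_n]$.*

*(iii) For $n<N$, $a_n^2+a_{n+1}^2+r_n^2\ge1-C_*\bar\eta$ on $[t_n,t_{n+1}]$. This interval contains a subinterval $J_n$ with $|J_n|\le1/\kappa_n$ and $\int_{J_n}\kappa_nr_n^2\,dt=1/3$.*

*If $\nu=0$, one solution and one sequence $t_n$ serve for all $N$.*

**Proof of Theorem 1.** Let $\nu=0$. Since $\|\mathbf U_0\|\to1$ as $g\to\infty$, we can fix $g$ so that

$$L_0^{-1}\le\tfrac12\eta_*^2,\qquad(1-C_*L_0^{-1/2})^2\ge(1-\delta)\|\mathbf U_0\|^2.\tag{3.12}$$

Put $T_*=\lim t_n\le3g$. By Lemma 2(ii), the field (3.8) is smooth on each $[0,t_n]$. By Proposition 1(ii), it is the only smooth solution with this datum. On $[t_n,t_{n+1}]$, Lemma 2(iii) and (3.12) place energy at least $(1-\delta)\|\mathbf U_0\|^2$ at wavenumbers above $\lambda^n$. Let $n\to\infty$. ∎

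**Proof of Theorem 2.** For (a), take any sequences $Ro_j\to0$ and $\nu_j\to\nu_0\in[0,1]$. The solution $\mathbf U^{\nu_0}$ is smooth on $[0,T]$, by Theorem 1 if $\nu_0=0$ and by the cited theorem otherwise. Proposition 1 shows that both $S(-t/Ro_j)\mathbf u_j$ and $\mathbf U^{\nu_j}$ converge to $\mathbf U^{\nu_0}$ in $L^2$, uniformly on $[0,T]$. Compactness of $[0,1]$ gives (a).

For (c), choose $n\ge1$ with $2\lambda^n>K$. Apply Lemma 2(i), (3.12) and Proposition 1(i) at time $t_n$.

For (b), we exhibit a non-resonant triad that acts faster than the rotation. Fix $Ro$ and consider the mode $l$ with positive helicity and wavevector

$$\boldsymbol\xi=\mathbf p_n^+-\mathbf q_n^-=2\mathbf b_{n+1}+2\lambda^nY\hat{\mathbf y}.$$

The $y$-components of wavevectors in $\mathcal M$ are $0$ and $\pm\lambda^jY$. Hence $l\notin\mathcal M$, and two wavevectors of $\mathcal M$ with sum $\boldsymbol\xi$ must both have $y$-component $\lambda^nY$. Comparing the other components, the only such pair is $p_n^+$ with the conjugate of $q_n^-$. By (3.2) its coupling to $l$ is a nonzero constant times $\lambda^n$, since $|\boldsymbol\xi|>\lambda^n|P-Q|$.

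Let $\mathcal N_l$ be the $l$-component of the full nonlinearity, and put $\mathbf v=S(t/Ro)\mathbf U^0$. We have shown that

$$\mathcal N_l(\mathbf v)=Z\kappa_nr_n^2e^{i\varphi(t)},\qquad|\dot\varphi|\le4/Ro,$$

with $Z>0$ independent of $n$. Let $e=\sup_{t\le t_{n+1}}\|\mathbf u-\mathbf v\|$, so that $e\le3$. The amplitude $u_l$ of $\mathbf u$ satisfies $|u_l|\le e$ and

$$\dot u_l=\mathcal N_l(\mathbf u)+(i\omega_l/Ro-\nu|\boldsymbol\xi|^2)u_l.$$

The divergence form of the nonlinearity gives

$$|\mathcal N_l(\mathbf u)-\mathcal N_l(\mathbf v)|\le|\boldsymbol\xi|\,(\|\mathbf u\|+\|\mathbf v\|)\,e\le C\kappa_ne.$$

Integrating over $J_n$, on which $\varphi$ varies by at most $4/(Ro\,\kappa_n)$, we obtain

$$2e\ge\frac Z3-Ce-\frac{C}{Ro\,\kappa_n}-C\nu\lambda^n,$$

with $C$ independent of $n$, $Ro$ and $\nu$. Choose $n$ so that $C/(Ro\,\kappa_n)\le Z/6$, and then let $\nu\to0$. This gives $\liminf e\ge c:=Z/(12+6C)$. By Proposition 1(ii), $\mathbf U^\nu\to\mathbf U^0$ on $[0,t_{n+1}]$, and (b) follows. ∎

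**Proof of Theorem 3.** Take $T=3g$ and $\zeta=\tan^2\theta=(1-\chi_*)/(1+\chi_*)\in(3,19)$. For small $\nu$, let $N\ge1$ be the largest index with $D_N\le\eta_*^2/2$. Since $D_{N+1}=\lambda^2D_N/16$, we have $D_N\ge8\eta_*^2/\lambda^2$.

By (3.12), Lemma 2 applies. It gives a smooth solution of (2.2) on $[0,t_N]$ with $a_N\ge1/2$ during a time $g_N/2$. Since $\mu_N\ge4\nu\lambda^{2N}$,

$$\mu_N\int_0^{t_N}a_N^2\,dt\ge\tfrac12D_N\ge4\eta_*^2/\lambda^2=:c'.$$

By Proposition 1(i) with $\nu_0=\nu$, the dissipation of $\mathbf u$ on $[0,t_N]$ in the carrier modes of index $N$ tends to the left side as $Ro\to0$. The other modes and later times contribute nonnegative amounts. ∎

**Proof of Theorem 4.** Take $\chi\in[1/2,1]$, $\nu=0$ and the datum (3.10) with $L_0\ge1$. Suppose a smooth solution exists on $[0,T]$. Setting $r_m(0)=0$ for $m\ge M$ gives finite, global solutions of (3.9). By Proposition 1(ii) they converge to the smooth solution, which therefore has the form (3.8).

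Energy conservation gives $r_n\le2$, so (3.11) implies $\gamma X_n-X_{n+1}\le2g_n$. Since $\gamma\ge1$ and $X_n\to0$, iteration gives $X_n\le3g_n$. On the other hand,

$$\frac d{dt}\sum_{n\le N}\gamma^na_n=-\gamma^{N+1}\kappa_Nr_N^2,$$

which tends uniformly to zero by smoothness. Hence $\sum_n\gamma^na_n=1$, and

$$T=\sum_n\gamma^nX_n(T)\le3g\sum_n(4/16)^n=4g.$$

So the lifespan is finite.

It remains to identify the boxes. We have $P=(\lambda+1)/w_+$, $Q=(\lambda-1)/(1-w_+)$ and $4\lambda\chi=P^2-Q^2$. Thus $w_+$ is a continuous, injective function of $\chi$, and it is rational at some $\chi\in(1/2,1)$. There $\chi$ and $Y^2$ are rational, so the boxes (3.6) have rational squared aspect ratios. At $\chi=1$ the flow is independent of $x$. We may then take $\ell_x=\ell_y$ and any $\ell_z/\ell_y$ that is a positive rational multiple of $Y$. ∎

## 4. Conclusions

Resonant wave theory has an intrinsic time limit at large Reynolds number, as Chen et al. (2004) suspected. For the flows constructed here it is exactly the blow-up time of the inviscid averaged equation. The resonant triads themselves carry the energy to scales whose turnover time is shorter than the rotation period, and at those scales the non-resonant triads cannot be neglected.

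All the carriers make the same angle with the rotation axis. Resonances among fast waves can therefore sustain a direct cascade with no drift towards two-dimensional modes. The drift predicted by Waleffe (1993) may hold statistically, but it does not hold for every solution.

Several questions remain open:

- Our boxes come arbitrarily close to the cube, but we have not treated the cube itself.
- Theorem 2(b) concerns the whole velocity field of an unforced flow. It does not show that the vertical average alone, which Chen et al. measured in forced flow, departs from two-dimensional dynamics.
- Theorem 3 takes $Ro\to0$ first and needs a particular viscosity ratio. Isotropic viscosity damps the two kinds of coupler unequally and destroys the form (3.8). We have not proved anomalous dissipation in that case.
- Our data are special, and we do not know whether generic data in a resonant box blow up.

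## Appendix A. Closure of the Resonant Chain

Measure frequencies in units of $2\cos\theta$, and put $f(\mathbf k)=|k_z|/(|\mathbf k|\cos\theta)$. Two modes can resonantly force a third only if $f$ at the sum of their wavevectors equals the modulus of the sum of their frequencies. We call this modulus $\Sigma$. Since $\mathcal M$ is closed under conjugation, it suffices to examine sums.

Shell $j$ consists of the carriers $\pm2\mathbf b_j$, each with frequencies $\pm1$, and, for $j\ge1$, the couplers

$$s_1(\mathbf b_j+\rho\mathbf b_{j-1})+s_2\lambda^{j-1}Y\hat{\mathbf y},\qquad\text{with frequency }\rho s_2F(\rho),\qquad s_1,s_2,\rho\in\{\pm1\}.$$

All of these have length $(2+o(1))\lambda^j$. For any $|\rho|\le3$, a vector of the displayed form has $f=F(\rho)$. Differentiating and using (3.5) gives, uniformly on that range,

$$\lambda F'(\rho)=\frac{4-\chi}8+o(1).$$

Consequently

$$F\text{ is strictly increasing on }[-3,3],\qquad w_+-w_-\ge\frac{3/4+o(1)}\lambda.\tag{A.1}$$

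When two modes lie in different shells, $f$ at their sum differs by $o(1)$ from $f$ at the longer vector. There are five cases.

1. *Different shells, with a carrier in the higher one.* Here $f=1+o(1)$, while $\Sigma$ is within $o(1)$ of $0$, $\frac12$, $\frac32$ or $2$. There is no resonance.

2. *Two couplers in different shells.* Here $f=\frac12+o(1)$, while $\Sigma$ is within $o(1)$ of $0$ or $1$. There is no resonance.

3. *A coupler in shell $j$ and a carrier in shell $i<j$.* Since $f=\frac12+o(1)$, the frequencies must have opposite signs, so $\Sigma=1-F(\rho)=F(-\rho)$. If $i\le j-2$, then $f=F(\rho)+O(\lambda^{-2})$, which (A.1) rules out. If $i=j-1$, then $f=F(\rho\pm2)$, and (A.1) forces $\rho\pm2=-\rho$. This is a triad (3.4).

4. *A coupler and a carrier in the same shell.* Here $\Sigma$ is $1+F(\rho)$ or $F(-\rho)$. If the carrier wavevector is $2s_1\mathbf b_j$, then $f=\sqrt3/2+o(1)$ and there is no resonance. If it is $-2s_1\mathbf b_j$, the sum is a coupler wavevector with $f=F(-\rho)$. Resonance then gives a triad (3.4).

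5. *Two non-parallel couplers in the same shell.* Suppose first that they have the same $\rho$. If their signs $s_2$ agree, then $f=0\ne\Sigma$. If these differ, then $\Sigma=0\ne f$.

   Now suppose they have opposite $\rho$. If their signs $s_2$ differ, the sum is a carrier wavevector and we obtain (3.4). If these agree, then $\Sigma=w_+-w_-=o(1)$, and $f$ is one of
   $$\frac\lambda{\sqrt{\lambda^2+Y^2}}=\frac12+o(1),\qquad\frac1{\sqrt{1+Y^2}}=\frac{1/\sqrt3+o(1)}\lambda.$$
   Neither equals $\Sigma$, by (A.1) and $1/\sqrt3<3/4$.

Two carriers in the same shell are parallel, so the list is complete. In each resonant case the wavevector and the nonzero frequency determine the third mode uniquely. All estimates are uniform in the shell indices. This proves Lemma 1. ∎

## Appendix B. The Sequence of Collisions

Constants in this appendix depend only on $\lambda$ and $\chi_*$. We take $\eta_*$ small, which makes $L_0$ large. The sequences $L_n^{-1}$ and $D_n$ are geometric, so $\sum_{n\le N}\eta_n\le4\bar\eta$. Also $16^n\le L_n$.

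First set $r_m(0)=0$ for $m\ge M$, where $M>N$. The system is then finite and its energy is nonincreasing and at most $2$. In particular $|a_n|$, $r_n$ and $|a_n-a_{n+1}|$ are all at most $2$. Formula (3.11) holds for $n<M$. All bounds below are independent of $M$.

**Tail estimate.** Suppose $r_m\le e^{-L_m/16}$ for all $m\ge j$ on $[0,t]$, where $t\le3g$. Since $g\kappa_m=16^mL_m\le L_m^2$, integration of (3.9) gives, for $m>j$,

$$|a_m|\le3\big(L_{m-1}^2e^{-L_{m-1}/8}+L_m^2e^{-L_m/8}\big)\le e^{-L_{m-1}/16},\qquad|X_m|\le g_m/L_m.\tag{B.1}$$

**Induction hypothesis.** Assume that $t_n\le2\sum_{j<n}g_j$ has been found, that (ii) holds on $[0,t_n]$, and that $V=a_n(t_n)$ satisfies $|V-1|\le1/100$. For $n\ge1$, assume also that

$$X_n(t_n)=\tfrac78g_n,\qquad r_{n-1}(t_n)\le\exp(-\tfrac34\kappa_{n-1}g_n).\tag{B.2}$$

The hypothesis holds for $n=0$ with $t_0=0$. Let $[t_n,t_e]$ be the largest interval on which

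$$X_{n+1}\le\tfrac78g_{n+1},\qquad t-t_n\le2g_n,\qquad r_{n-1}\le\exp(-\tfrac18\kappa_{n-1}g_n),\qquad r_m\le e^{-L_m/16}\ \ (m>n).\tag{B.3}$$

The third condition is omitted when $n=0$. We show that the last three conditions are strict at $t_e$.

For $m>n$, (B.1) and (B.3) give $X_m\le\frac78g_m$ and $|X_{m+1}|\le g_m/100$. By (3.11), the fourth condition is strict.

**The collision.** Write $\eta=\eta_n$ and $I(t)=\int_{t_n}^t\kappa_nr_n^2$. On $[t_n,t_e]$, the terms $\kappa_{n\pm1}r_{n\pm1}^2$ have integral $O(L_n^{-1})$, and the viscous terms in the equations for $a_n$, $a_{n+1}$ and $r_n$ have integral $O(D_n)$. The initial values of $a_{n+1}$ and $r_n$ are $O(L_n^{-1})$. Therefore

$$a_n=V-I+O(\eta^2),\qquad a_{n+1}=I+O(\eta^2),\qquad a_n^2+a_{n+1}^2+r_n^2=V^2+O(\eta^2).\tag{B.4}$$

Eliminating $a_n$ and $a_{n+1}$ gives

$$0\le\dot I=\kappa_nr_n^2=\kappa_n\big[2I(V-I)+O(\eta^2)\big].\tag{B.5}$$

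Thus $I$ is nondecreasing and $I\le V+O(\eta^2)$. While $\eta\le I\le V-\eta$ we have $\dot I\ge\kappa_n\eta$, so this phase lasts at most $2/(\kappa_n\eta)\le2\eta g_n$.

Let $t_c$ be the first time at which $I=\eta$, or $t_e$ if there is none. The pair $(a_n,a_{n+1})$ equals $(V,0)+O(\eta)$ before $t_c$ and $(0,V)+O(\eta)$ after $t_c+2\eta g_n$. Integrating, and using (B.1) at $t_n$,

$$\begin{aligned}X_n(t)&=X_n(t_n)+V\big(\min(t,t_c)-t_n\big)+O(\eta g_n),\\ X_{n+1}(t)&=V\max(t-t_c,0)+O(\eta g_n).\end{aligned}\tag{B.6}$$

**Duration.** We have $r_n\le2$ and $\mu_n't=O(16^nD_n)=O(L_nD_n)$. So (3.11) gives $X_n-X_{n+1}\le g_n+O(\eta^2g_n)$. Use this in (B.6) at $t_c$, and use the first condition of (B.3) at $t_e$. The result is

$$V(t_e-t_n)\le g_n-X_n(t_n)+\tfrac7{128}g_n+O(\eta g_n).$$

Hence $t_e-t_n<2g_n$ always, and $t_e-t_n<g_n/4$ when $n\ge1$. Since $\log r_{n-1}$ grows at rate at most $2\kappa_{n-1}$, (B.2) then gives $r_{n-1}\le\exp(-\frac14\kappa_{n-1}g_n)$. The second and third conditions of (B.3) are therefore strict.

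**Completion of the step.** By continuity, the first condition is an equality at $t_e$. Put $t_{n+1}=t_e$. By (B.6),

$$V(t_{n+1}-t_c)=\tfrac78g_{n+1}+O(\eta g_n).$$

So the collision is over before $t_{n+1}-g_{n+1}/2$, and $a_{n+1}=V+O(\eta)$ from that time until $t_{n+1}$. Applying (3.11) and (B.6) between $t_c$ and $t_{n+1}$,

$$\log r_n(t_{n+1})\le\log2-\kappa_n\big(\tfrac78-O(\eta)\big)g_{n+1}\le-\tfrac34\kappa_ng_{n+1}.$$

This is (B.2) for $n+1$. Property (ii) for $n+1$ follows from (B.3) and (B.1). The accumulated change in $V$ is $O(\sum_{j\le n}\eta_j)=O(\bar\eta)$, which is below $1/100$ for small $\eta_*$. This closes the induction and proves (i).

The first claim of (iii) follows from (B.4). For the second, let $J_n$ be the interval on which $1/3\le I\le2/3$. There $\dot I\ge\kappa_n/3$ by (B.5), so $|J_n|\le1/\kappa_n$.

Finally, let $M\to\infty$. Each component and its time derivative are bounded uniformly in $M$. Along a diagonal subsequence the components converge uniformly on $[0,3g]$, and the times $t_n$ and the endpoints of $J_n$ converge. Equations (3.9) and properties (i)–(iii) pass to the limit. When $\nu=0$ we have $\bar\eta=\eta_0$ for every $N$, so the same subsequence can serve for all $N$. This proves Lemma 2. ∎

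## Appendix C. Averaging in the Energy Norm

Let $\mathcal P$ be the Leray projection and put

$$B(\tau;\mathbf a,\mathbf b)=-S(-\tau)\mathcal P\big[(S(\tau)\mathbf a\cdot\nabla)S(\tau)\mathbf b\big].$$

Its mean over $\tau$, denoted $\bar B$, gives the nonlinearity in (2.2). Since $S$ is unitary on every $H^s$, both $B$ and $\bar B$ satisfy

$$\|B(\mathbf a,\mathbf b)\|\le C\|\mathbf a\|_{H^2}\|\mathbf b\|_{H^1},\qquad\langle B(\mathbf a,\mathbf b),\mathbf b\rangle=0,\qquad|\langle B(\mathbf a,\mathbf b),\mathbf a\rangle|\le C\|\mathbf b\|_{H^3}\|\mathbf a\|^2.$$

For $\mathbf W=\mathbf U'-\mathbf U$ these give

$$\tfrac12\tfrac d{dt}\|\mathbf W\|^2\le C\|\mathbf U\|_{H^3}\|\mathbf W\|^2+C|\nu-\nu_0|\,\|\mathbf U\|_{H^2}\|\mathbf W\|.$$

Gronwall's inequality proves Proposition 1(ii).

For (i), let $\mathbf U_K=\mathbf U-\Pi_{>K}\mathbf U$. Then $(B-\bar B)(\mathbf U_K,\mathbf U_K)$ is a finite sum $\sum_j\mathbf c_j(t)e^{i\Omega_j\tau}$ with every $\Omega_j\ne0$. Define

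$$\mathbf W=S(t/Ro)\Big[\mathbf U+Ro\sum_j\frac{\mathbf c_j(t)}{i\Omega_j}e^{i\Omega_jt/Ro}\Big].$$

Substitution shows that $\mathbf W$ solves (2.1) up to a residual $\mathbf R$. Its terms are $(B-\bar B)(\mathbf U_K,\mathbf U_K)-(B-\bar B)(\mathbf U,\mathbf U)$, the difference of the viscous terms, and terms of order $Ro$. For bounded $Ro$ and $\nu$ it follows that

$$\|\mathbf R\|\le C/K+C|\nu-\nu_0|+C_KRo,\qquad\|\nabla\mathbf W\|_\infty\le C+C_KRo,$$

with $C$ independent of $K$.

Combine the energy inequality for $\mathbf u$, its weak formulation tested against $\mathbf W$, and the energy identity for $\mathbf W$. The Coriolis term cancels, leaving

$$\|(\mathbf u-\mathbf W)(t)\|^2\le C_KRo^2+2\int_0^t\big(\|\nabla\mathbf W\|_\infty\|\mathbf u-\mathbf W\|^2+\|\mathbf R\|\,\|\mathbf u-\mathbf W\|\big)\,dt'.$$

Apply Gronwall's inequality, let $(Ro,\nu)\to(0,\nu_0)$, and then let $K\to\infty$. ∎
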